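\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem,times}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}\newtheorem{definition}[lemma]{Definition}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\est}{\textsc{est}}
\newcommand{\dist}{\textsc{dist}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Nhd}{N}

\title{Which Subgraphs Can Be Counted in Sublinear Space?\\ A Classification for Graph Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Triangles and four-cycles in a stream of $m$ edges can be counted approximately in a constant number of passes and $\tO(m/\sqrt T)$ space, provided there are at least $T$ of them. We determine all pattern graphs that admit a bound of the form $m/T^{\lambda}$ with $\lambda>0$, and the best exponent for each.

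Among graphs without isolated vertices there are exactly four such families. Matchings can be counted in polylogarithmic space. The optimal exponent is $2/t$ for the star $K_{1,t}$ (when $T\le m$), $1/t$ for the biclique $K_{2,t}$, and $1/(t+1)$ for the book $K_{1,1,t}$. For \emph{every} other pattern, distinguishing no copies from $\Omega(m^{1/5})$ copies in $p$ passes requires $\Omega(m/p)$ bits. For stars, bicliques and books our bounds are tight, up to polylogarithmic factors, over the whole range of $T$.
\end{abstract}

\section{Introduction}

Subgraph counting is one of the oldest problems in graph streaming~\cite{BKS02}. The edges of a graph $G$ arrive in arbitrary order, and we want to estimate the number $\#H(G)$ of subgraphs, not necessarily induced, that are isomorphic to a fixed pattern $H$. A single copy is usually impossible to find without storing most of the stream. Algorithms are therefore given a lower bound $T$ on the count, and their space is measured in terms of $T$ and the number of edges $m$.

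Chakrabarti and Haris~\cite{CH21}, who study simplices in hypergraphs, distinguish two regimes. When copies are \emph{abundant}, one can try to sample a copy directly. When they are \emph{meager}, one hopes for space $m/T^\lambda$, so that any polynomial number of copies gives a polynomial saving. They obtain such a bound for simplices and ask for the best $\lambda$.

The same question can be asked for any pattern, and even for ordinary graphs it has been answered one pattern at a time. The exponent is $1/2$ for the triangle~\cite{MVV16,CJ17}. It is also $1/2$ for the four-cycle, a result of 2026~\cite{LNP26}. We answer the question for every graph.

\subsection{Our Results}

Patterns have no isolated vertices. The \emph{book} $K_{1,1,t}$ consists of $t$ triangles on a common edge, so $K_{1,1,1}$ is the triangle and $K_{1,1,2}$ is the diamond. Constants may depend on $H$, and $\eta>0$ denotes a sufficiently small such constant. The notation $\tO$ hides factors polynomial in $\log n$ and $1/\eps$, where $n$ is the number of vertices and $\eps$ is the relative error.

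\begin{theorem}[Classification; informal]\label{thm:main}
Let $H$ be a fixed graph, let $\eps\le1/4$ be constant, and let $1\le T\le\eta m^{1/5}$. Up to polylogarithmic factors, the constant-pass space complexity of estimating $\#H(G)$ is as follows.
\begin{center}\upshape
\begin{tabular}{llc}
\toprule
Pattern $H$ & Space & Passes used\\
\midrule
a matching & $1$ & $1$\\
a star $K_{1,t}$, $t\ge2$ & $m/T^{2/t}$ & $2$\\
a biclique $K_{2,t}$, $t\ge2$ & $m/T^{1/t}$ & $3$\\
a book $K_{1,1,t}$, $t\ge1$ & $m/T^{1/(t+1)}$ & $2$\\
any other graph & $m$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
The lower bounds hold even for distinguishing $\#H(G)=0$ from $\#H(G)\ge T$.
\end{theorem}

Thus the tractable connected patterns are exactly those that are counted by a moment of the degrees, of the codegrees of all pairs, or of the codegrees of edges. For $K_{3,3}$, $K_4$, the four-wheel, or any tree that is not a star, polynomially many copies may be of no help. If $H$ is in the last row and is not complete multipartite, the linear lower bound even holds up to $T=\eta m$.

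For the tractable families we settle the abundant regime as well. When $t\ge2$, each of the three patterns below has $O(m^t)$ copies.

\begin{theorem}[Full trade-offs; informal]\label{thm:full}
Let $t\ge2$ and $1\le T\le\eta m^t$, and put
\begin{equation}\label{eq:g}
 g:=\max\big\{1,\,(T/m)^{1/(t-1)}\big\}.
\end{equation}
Up to polylogarithmic factors, the constant-pass space complexity is
\[
 \frac{mg}{T^{2/t}}\ \text{ for }K_{1,t},\qquad
 \frac{m}{T^{1/t}}\ \text{ for }K_{2,t},\qquad
 \frac{m}{\max\{T^{1/(t+1)},\,g\}}\ \text{ for }K_{1,1,t}.
\]
\end{theorem}

The formal upper bounds are Theorems~\ref{thm:biclique}--\ref{thm:stars}, and the formal lower bounds are Theorems~\ref{thm:hard} and~\ref{thm:tight}. The algorithm for the triangle is taken from~\cite{MVV16}. Proposition~\ref{prop:onepass} adds that bicliques and books also become hard if only one pass is allowed.

\subsection{Closely Related Previous Work}

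The multi-pass complexity of triangle counting is $\widetilde\Theta(\min\{m/\sqrt T,m^{3/2}/T\})$~\cite{MVV16,CJ17,BC17}. For four-cycles, McGregor and Vorotnikova~\cite{MV20} proved an upper bound of $\tO(m/T^{1/4})$ and a lower bound of $\Omega(m/\sqrt T)$. Vorotnikova~\cite{Vor20} improved the former to $\tO(m/T^{1/3})$, and L\"uderssen, Neumann and Peng~\cite{LNP26} closed the gap with a three-pass algorithm. Their theorem is the case $t=2$ of our Theorem~\ref{thm:biclique}, and we build on their sampling scheme.

For general $H$ the known multi-pass bound is $\tO(m^{\rho(H)}/T)$, where $\rho$ is the fractional edge cover number~\cite{AKK19,FP22}. This is sublinear only when $T\gg m^{\rho(H)-1}$. Bera and Chakrabarti~\cite{BC17} proved lower bounds for cycles and cliques, including $\Omega(\min\{m^{r/2}/T,\,m/T^{1/(r-1)}\})$ for $K_r$. Kallaugher, McGregor, Price and Vorotnikova~\cite{KMPV19} ruled out sublinear space for cycles of length at least five. We know of no earlier classification of all patterns in terms of $m$ and $T$.

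\subsection{Other Related Work}

Shih, Tsai, Tsai and Wu~\cite{STTW26} classify the patterns for which a \emph{single} copy can be found in $n^{2-\Omega(1)}$ space. There the dividing line is bipartiteness. Their reductions from multiparty disjointness have the same general form as ours. Kallaugher, Kapralov and Price~\cite{KKP18} study linear sketches for arbitrary patterns in bounded-degree inputs. Star counting is close to frequency moment estimation, and our bounds for stars adapt the standard arguments for that problem~\cite{AMS99,IW05}.

\section{Our Techniques}

\paragraph{Bicliques.}
As in~\cite{LNP26}, we sample two vertex sets at rates whose product is about $T^{-1/t}$, and store the edges between them. A direct estimator fails because of \emph{heavy} vertices, which lie in many copies. We treat these in the manner of Indyk and Woodruff~\cite{IW05}: we sample each with probability proportional to its weight, discover which heavy vertices were sampled, and weigh them in a later pass.

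To discover a vertex, it is enough to see one copy through it. The analysis may therefore discard all but a constant fraction of these copies, without the algorithm knowing which. Ramsey's theorem and the Kruskal--Katona theorem supply a constant fraction that is well spread.

\paragraph{Books.}
We use heavy/light edge partitioning~\cite{MVV16,CJ17,CH21}. The additional observation is that few books have a light spine and a very heavy side edge, since such an edge is itself the spine of many more books.

\paragraph{Lower Bounds.}
We hide a few edges that are needed by all $T$ copies of $H$. The difficulty is that the rest of the input must contain $T$ near-copies of $H$ and no actual copy. We show that cloning a carefully chosen vertex achieves this unless $H$ is a matching or is complete multipartite. For complete multipartite $H$ we use a graph in which the hidden edges lie in many triangles, yet into which $H$ cannot be embedded in a prescribed way. Incidence geometry provides such graphs once $H$ has minimum degree three. The complete multipartite graphs of smaller minimum degree are precisely the stars, bicliques $K_{2,t}$ and books.

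\section{Preliminaries}

The input is a simple graph $G=(V,E)$ with $V=[n]$ and $|E|\le m\le n^2$. For $u\ne v$, let $C(u,v):=\Nhd(u)\cap\Nhd(v)$, and let $c(u,v):=|C(u,v)|$ be the \emph{codegree}. Write $d_v$ for the degree of $v$. We suppress an additive $\tO(1)$ in space bounds.

\begin{definition}[The problems]
In $\est_H(m,T,\eps)$ we must output a number within $\eps\max\{T,\#H(G)\}$ of $\#H(G)$. In $\dist_H(m,T)$ we must distinguish $\#H(G)=0$ from $\#H(G)\ge T$. In both cases the success probability must be at least $2/3$.
\end{definition}

An algorithm for $\est_H$ gives a $(1\pm\eps)$-estimate under the promise $\#H(G)\ge T$, and it solves $\dist_H$ if $\eps<1/2$. When designing algorithms we may treat $T$ as an \emph{upper} bound on the count.

\begin{lemma}[Guessing]\label{lem:guess}
Let $S$ be nonincreasing. Suppose that for every $T\ge1$ some $p$-pass algorithm has, on inputs with $\#H(G)\le T$, expected space $\tO(S(T))$ and additive error $O(\eps T)$ with probability at least $9/10$. Then $\est_H(m,T,\eps)$ can be solved in $p$ passes and worst-case space $\tO(S(T))$.
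\end{lemma}
\begin{proof}
Run the algorithm in parallel for $T_j=2^jT$, $j=0,\dots,J$, where $J$ is least with $T_J\ge n^{|V(H)|}$. Abort any run that exceeds $100$ times its space bound. After rescaling $\eps$ and taking medians, we may assume that every guess $T_j\ge\#H(G)$ yields error at most $\eps T_j/8$. Scan downwards from $j=J$, and return the first estimate that is at least $3T_j/8$, or the one for $j=0$ if there is none. Moving past $j$ certifies $\#H(G)\le T_{j-1}$, so only valid guesses are consulted. At the stopping point, $T_j\le4\max\{T,\#H(G)\}$.
\end{proof}

In Sections~\ref{sec:biclique} and~\ref{sec:other} we therefore assume $\#H(G)\le T\le n^{O(1)}$ and aim for error $O(\eps T)$. We take $\eps$ to be smaller than a suitable constant, and set
\[
 \Lambda:=C_0\,\eps^{-1}\log n,\qquad \kappa:=\Lambda^2,
\]
where $C_0$ is a sufficiently large constant. Constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $C_0$.

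A \emph{sample of rate $q$} contains each vertex (or edge) with probability $q$. It is represented by an $\ell$-wise independent hash function, with $\ell=\Theta(\log n)$ even. Different samples are independent unless stated otherwise. For a sum $Y$ of $\ell$-wise independent variables in $[0,b]$, Bellare and Rompel~\cite{BR94} show that $\Pr[|Y-\EE Y|\ge a]\le8((\ell b\,\EE Y+\ell^2b^2)/a^2)^{\ell/2}$. Hence, with probability at least $1-n^{-10}$,
\begin{equation}\label{eq:tail}
 |Y-\EE Y|\le\eps\max\{\EE Y,\ \kappa b/4\}.
\end{equation}

\begin{lemma}[Spread families]\label{lem:spread}
Let $\cF$ be a nonempty multiset of $k$-sets. Sample each element $x$ with probability $q_x$, $2k$-wise independently, and put $\pi(B):=\prod_{x\in B}q_x$. Suppose that every nonempty set $B$ lies in at most $\Delta\pi(B)$ members of $\cF$. Let $\Psi$ be the sum of $1/\pi(A)$ over the fully sampled members $A$. Then
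\[
 \EE\Psi=|\cF|,\qquad \Var\Psi\le2^k\Delta|\cF|,\qquad
 \Pr[\Psi>0]\ge\big(1+2^k\Delta/|\cF|\big)^{-1}.
\]
\end{lemma}
\begin{proof}
The terms for $A$ and $A'$ have covariance $1/\pi(A\cap A')-1$. For fixed $A$, each nonempty value of $A\cap A'$ contributes at most $\Delta$ in total. The last claim follows from $\Pr[\Psi>0]\ge(\EE\Psi)^2/\EE\Psi^2$.
\end{proof}

We also use two classical facts. By the Kruskal--Katona theorem, a family of at most $M$ sets of size $j\le t$ contains all the $j$-subsets of only $O(M^{t/j})$ sets of size $t$. By Ramsey's theorem, there is a constant $c_0=c_0(t)\ge t$ such that every two-coloring of the subsets of a $c_0$-set has a \emph{homogeneous} $t$-subset, meaning one within which the color of a subset depends only on its size. By averaging, at least a $1/\binom{c_0}{t}$ fraction of the $t$-subsets of any larger set are homogeneous.

\section{An Optimal Algorithm for Bicliques}\label{sec:biclique}

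Fix $t\ge2$. A \emph{configuration} is a triple $(u,v,X)$ in which $u\ne v$ and $X$ is a $t$-subset of $C(u,v)$. We call $u$ its \emph{root} and the elements of $X$ its \emph{pages}. The number of configurations is
\[
 W:=\sum_{u\ne v}\binom{c(u,v)}{t},
\]
where the sum is over ordered pairs. This is $2\,\#K_{2,t}(G)$ for $t\ge3$ and $4\,\#K_{2,2}(G)$ for $t=2$. After replacing $T$ by $4T$, our task is to estimate $W$ given that $W\le T$. Put $N:=T^{1/t}$. Since $\binom ct\ge(c/t)^t$ for $c\ge t$, every codegree is at most $tN$.

\subsection{The Algorithm}

\begin{definition}[Rich vertices]
A vertex $u$ is \emph{$\theta$-rich} if it is the root of at least $\theta T$ configurations $(u,v,X)$ with $c(u,v)\le\theta N$.
\end{definition}

There are at most $1/\theta$ such vertices. The following lemma, proved in Section~\ref{sec:discovery}, finds nearly all of those that fall in a sample.

\begin{lemma}[Discovery]\label{lem:discovery}
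Let $1/N\le\theta\le1$, and let $U_\theta$ be a vertex sample of rate $\pi_\theta:=\min\{1,\Lambda^3\theta\}$. There is a random set $D_\theta\subseteq V$, independent of $U_\theta$, such that:
\begin{enumerate}[label=(\alph*),nosep]
\item $\EE|U_\theta\cap D_\theta|=\tO(1)$;
\item $U_\theta\cap D_\theta$ can be listed in two passes and expected space $\tO(m/N)$;
\item the expected number of $\theta$-rich vertices outside $D_\theta$ is at most $2/(\Lambda^3\theta)$.
\end{enumerate}
\end{lemma}

Using one hash function, take nested vertex samples $V=Z_0\supseteq Z_1\supseteq\cdots$, where $Z_i$ has rate $2^{-i}$. The \emph{level} of a pair $(u,v)$ is the least $i$ with $|C(u,v)\cap Z_i|\le\kappa$. For this $i$, put $\hat c(u,v):=2^i|C(u,v)\cap Z_i|$. We treat all levels $i\le\log n$ in parallel and add the results.

Fix $i$. Put $Z:=Z_{\max\{i-1,0\}}$ and $\gamma:=2\kappa2^i/N$. Define $f(u,v):=\binom{\hat c(u,v)}{t}$ if $u\ne v$ and the pair has level $i$, and $f(u,v):=0$ otherwise. Note that $f(u,v)$ can be computed from $C(u,v)\cap Z$. Let
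\[
 w(u):=\sum_v f(u,v),\qquad F_i:=\sum_u w(u).
\]
If $\Lambda^4\gamma>1$, we store all edges incident to $Z$ and compute $F_i$ exactly. Otherwise we take vertex samples $A,B$ of rate $a:=\Lambda^4\gamma$ and $R$ of rate $\kappa\gamma$, and define
\[
 \hat w(u):=\frac1{\kappa\gamma}\sum_{v\in R}f(u,v).
\]
Call $u$ \emph{heavy} if $\hat w(u)\ge\Lambda\gamma T$, and \emph{light} otherwise. For heavy $u$, let $\theta(u)$ be the integer power of two with $2\theta(u)T\le\hat w(u)<4\theta(u)T$. We estimate $F_i$ as follows.

\begin{description}
\item[Pass 1.] Store the edges between $Z$ and $A\cup B\cup R$. They determine $f$ on all pairs from $A\cup B\cup R$, and hence $\hat w$ on $A\cup B$. Let $Y_{\rm L}$ be $a^{-2}$ times the sum of $f(u,v)$ over light $u\in A$ and light $v\in B$.
\item[Passes 1 and 2.] For every power of two $\theta\in[1/N,1]$, list $U_\theta\cap D_\theta$.
\item[Pass 3.] For each listed $u$, store the edges $ux$ for which $x\in Z$ and $x$ has a neighbor in $R$. They determine $\hat w(u)$. Let $Y_{\rm H}$ be the sum of $\hat w(u)/\pi_{\theta(u)}$ over heavy $u$ with $u\in U_{\theta(u)}\cap D_{\theta(u)}$.
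\item[Output.] Return $Y_{\rm L}+2Y_{\rm H}$.
\end{description}

\subsection{Analysis of the Algorithm}

\paragraph{Levels.}
A pair of codegree $c\le\kappa$ has level $0$ and $\hat c=c$. If $c>\kappa$, choose $i^*$ with $\kappa/4<c2^{-i^*}\le\kappa/2$. By~\eqref{eq:tail}, $|C(u,v)\cap Z_i|=(1\pm\eps)c2^{-i}$ for all $i\le i^*$. So the level is at most $i^*\le\log n$, and $\hat c=(1\pm\eps)c$. Condition on nested samples for which this holds for all pairs. Then
\[
 \sum_iF_i=(1\pm O(\eps))W\le2T.
\]
Moreover, pairs of level $i$ satisfy $c,\hat c\le\gamma N$.

\paragraph{Weights.}
Fix a level with $\Lambda^4\gamma\le1$. Then $f\le\gamma^tT\le\gamma^2T$. By~\eqref{eq:tail} with $b=\gamma T/\kappa$, we may condition on a sample $R$ with
\[
 |\hat w(u)-w(u)|\le\eps\max\{w(u),\gamma T\}\quad\text{for all }u.
\]
Heavy vertices then have $\hat w=(1\pm\eps)w$, and there are $O(1/(\Lambda\gamma))$ of them. Light vertices have $w\le2\Lambda\gamma T$. Let $F_{\rm LL}$ and $F_{\rm HH}$ be the sums of $f$ over pairs of light vertices and pairs of heavy vertices. Since $f$ is symmetric,
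\begin{equation}\label{eq:split}
 F_i=F_{\rm LL}+2\sum_{u\text{ heavy}}w(u)-F_{\rm HH},
 \qquad F_{\rm HH}=O\Big(\frac{\gamma^2T}{\Lambda^2\gamma^2}\Big)=O\Big(\frac{T}{\Lambda^2}\Big).
\end{equation}

\paragraph{Light Vertices.}
We have $\EE Y_{\rm L}=F_{\rm LL}$. The terms for $(u,v)$ and $(u',v')$ are independent unless $u=u'$ or $v=v'$. Therefore
\[
 \Var Y_{\rm L}\le\frac1{a^2}\sum_{u,v}f(u,v)^2+\frac2a\sum_{u\text{ light}}w(u)^2
 \le2T\Big(\frac{\gamma^2T}{a^2}+\frac{4\Lambda\gamma T}{a}\Big)=O\Big(\frac{T^2}{\Lambda^3}\Big).
\]

\paragraph{Heavy Vertices.}
Let $u$ be heavy and $\theta=\theta(u)$. Then $\theta>\Lambda\gamma/4\ge\gamma\ge1/N$. The pairs $(u,v)$ of level $i$ have codegree at most $\theta N$, and they carry at least $(1-O(\eps))\hat w(u)\ge\theta T$ configurations. So $u$ is $\theta$-rich, and in particular $\theta\le1$.

Define $Y^*$ like $Y_{\rm H}$, but without the condition $u\in D_{\theta(u)}$. Then $\EE Y^*=\sum_{u\text{ heavy}}\hat w(u)$, and
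\[
 \Var Y^*\le\sum_{u\text{ heavy}}\frac{\hat w(u)^2}{\Lambda^3\theta(u)}=O\Big(\frac{T^2}{\Lambda^3}\Big).
\]
Also $Y^*\ge Y_{\rm H}$. Since $D_\theta$ is independent of $U_\theta$, Lemma~\ref{lem:discovery}(c) gives
\[
 \EE[Y^*-Y_{\rm H}]=\sum_{u\text{ heavy}}\hat w(u)\Pr[u\notin D_{\theta(u)}]
 \le\sum_\theta4\theta T\cdot\frac{2}{\Lambda^3\theta}=O\Big(\frac T{\Lambda^2}\Big).
\]
By~\eqref{eq:split} and the inequalities of Chebyshev and Markov, the output for level $i$ is $F_i\pm O(\eps F_i+T/\Lambda)$, except with probability $O(1/\Lambda)$. Summing over the levels gives error $O(\eps T)$ and failure probability $O(1/C_0)+o(1)$.

\paragraph{Space Bound.}
A level with $\Lambda^4\gamma>1$ stores $O(m2^{-i})=\tO(m/N)$ edges in expectation. Any other level stores $O(ma2^{-i})=\tO(m/N)$ edges between $Z$ and $A\cup B\cup R$. Pass 3 stores at most as many edges again for each listed vertex. The lists have expected size $\tO(1)$ and are independent of $Z,A,B,R$. With Lemma~\ref{lem:guess}, we obtain the following.

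\begin{theorem}\label{thm:biclique}
For $H=K_{2,t}$ with $t\ge2$, the problem $\est_H(m,T,\eps)$ can be solved in three passes and $\tO(m/T^{1/t})$ space.\qed
\end{theorem}

\subsection{Proof of the Discovery Lemma}\label{sec:discovery}

Write $L:=\Lambda^3$ and $U:=U_\theta$. We use two tests, which extend the two ways of detecting a four-cycle in~\cite{LNP26}. Each uses fresh vertex samples $S$ and $P$.
\begin{description}
\item[Test A.] $S$ has rate $\theta$, and $P$ has rate $q=\theta^{-2/t}/N$. A vertex $u$ passes if there is a configuration $(u,v,X)$ with $v\in S$ and $X\subseteq P$.
\item[Test B.] $S$ has rate $1/N$, and $P$ has rate $q=\theta^{-1/(t-1)}/N$. A vertex $u$ passes if there is a configuration $(u,v,X)$ with $v\in S$ and $|X\cap P|\ge t-1$.
\end{description}
In both tests $q\le1/(\theta N)\le1$. Repeat each test $\lceil L^4\rceil$ times, and let $D_\theta$ be the set of vertices that pass at least once.

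In either test, a given configuration makes its root pass with probability at most $t/(\theta T)$. Since $W\le T$, we get $\EE|D_\theta|=O(L^4/\theta)$, which proves (a).

For Test A we store the edges between $P$ and $U\cup S$. For Test B we store the edges between $P$ and $U$, and all edges incident to $S$. A configuration that makes $u\in U$ pass Test B then has at most one unstored edge, and we recognize the configuration when that edge arrives in the second pass. As $\theta q\le1/N$, each edge is stored with probability $\tO(1/N)$. This proves (b).

We turn to (c). Call a $t$-set $X$, and any configuration with page set $X$, \emph{crowded} if $X$ has more than $L^2/\theta$ common neighbors. Since there are at most $1/\theta$ rich vertices, at most a $1/L^2$ fraction of the configurations on a crowded set have a rich root. So at most $T/L^2$ crowded configurations have a rich root. Consequently, all but $1/(L\theta)$ rich vertices are the root of at most $\theta T/L$ crowded configurations.

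Fix such a vertex $u$. We show that it passes one of the tests with probability $\Omega(L^{-3})$. It then lies outside $D_\theta$ with probability $e^{-\Omega(L)}\le1/L$, and (c) follows.

Split the configurations $(u,v,X)$ with $c(u,v)\le\theta N$ according to whether $c(u,v)\ge c_0$. Let $\cC$ be the larger class, and let $s:=|\cC|\ge\theta T/2$.

\paragraph{Case 1: Codegrees at Least $c_0$.}
We use Test A, for which $q^{-t}=\theta^2T$. For $1\le j\le t$, call a $j$-set \emph{popular} if it lies in the page sets of more than $L^3sq^j$ members of $\cC$. There are $O(L^{-3}q^{-j})$ popular $j$-sets. By Kruskal--Katona, the number of $t$-sets all of whose $j$-subsets are popular is $O(L^{-3}q^{-t})=O(\theta^2T/L^3)$. An uncrowded $t$-set is the page set of at most $L^2/\theta$ members of $\cC$. Hence the number of members for which, for some $j$, every set of $j$ pages is popular is at most
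\[
 O\Big(\frac{\theta^2T}{L^3}\cdot\frac{L^2}{\theta}\Big)+\frac{\theta T}{L}=O\Big(\frac sL\Big).
\]

For each $v$ that occurs in $\cC$, all $t$-subsets of $C(u,v)$ occur with it. By Ramsey's theorem, at least $s/\binom{c_0}{t}$ members therefore have a page set that is homogeneous with respect to popularity. If such a page set has one popular $j$-subset, then all its $j$-subsets are popular. Since $L$ is large, it follows that $\Omega(s)$ members have no popular set of pages at all.

Let $\cF$ consist of the sets $\{v\}\sqcup X$ for these members. Here $v$ and $X$ lie in two disjoint copies of $V$, sampled by $S$ and $P$ respectively. A set of $j\ge1$ pages lies in at most $L^3sq^j$ members of $\cF$. A set made of $v$ and $j\ge0$ pages lies in at most
\[
 (\theta N)^{t-j}\le q^{j-t}=\theta T\cdot\theta q^j\le2s\cdot\theta q^j
\]
members. Lemma~\ref{lem:spread} with $\Delta=L^3s$ gives the required probability.

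\paragraph{Case 2: Codegrees Below $c_0$.}
We use Test B, for which $\theta Tq^{t-1}=N$. Each $v$ now occurs in $O(1)$ members of $\cC$. Any two vertices have at most $tN$ common neighbors, so they occur together as pages in $O(N)$ members.

Call a vertex \emph{popular} if it is a page of more than $L^3sq$ members. There are $O(L^{-6}q^{-2})$ pairs of popular vertices. If $t\ge3$, the number of members with two popular pages is therefore $O(L^{-6}Nq^{1-t})=O(s/L^6)$. If $t=2$, then $q^{-2}=\theta^2T$, and this number is at most
\[
 O\Big(\frac{\theta^2T}{L^6}\cdot\frac{L^2}\theta\Big)+\frac{\theta T}L=O\Big(\frac sL\Big).
\]
So at least $s/2$ members have at most one popular page. From each of them delete one page, in such a way that the remaining set $X'$ has no popular vertex. Let $\cF$ be the multiset of the sets $\{v\}\sqcup X'$.

A single page lies in at most $L^3sq$ members of $\cF$. A set of $j$ pages, where $2\le j\le t-1$, lies in $O(N)=O(sq^j)$ members. A set $B$ that includes some $v$ lies in $O(1)$ members, and if it lies in any, then $\pi(B)\ge q^{t-1}/N\ge1/(2s)$. Lemma~\ref{lem:spread} with $\Delta=O(L^3s)$ completes the proof.\qed

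\section{Algorithms for Books, Stars and Matchings}\label{sec:other}

\subsection{Books}

Let $t\ge2$, and write $\tau_e:=c(u,v)$ for an edge $e=uv$. A book consists of a \emph{spine} $uv\in E$ and $t$ \emph{pages} from $C(u,v)$. So the number of books is $\sum_e\binom{\tau_e}t\le T$. We give two algorithms with space $\tO(m/N)$, for two choices of $N$. If $N<\Lambda^4$, both simply store the graph.

\paragraph{Heavy/Light Edge Partitioning.}
In pass 1, store all edges incident to a vertex sample $Z$ of rate $\kappa/N$. This determines $\hat\tau_{uv}:=(N/\kappa)|C(u,v)\cap Z|$ for every pair. By~\eqref{eq:tail}, we may condition on $|\hat\tau_e-\tau_e|\le\eps\max\{\tau_e,N\}$ for all $e$. Call $e$ \emph{heavy} if $\hat\tau_e\ge2N$, and \emph{light} otherwise. Heavy edges have $\tau_e\ge N$. So adding up $\binom{\hat\tau_e}t$ over the heavy edges in pass 2 counts the books with a heavy spine to within a factor $1\pm O(\eps)$. Light edges have $\tau_e\le3N$, and it remains to count the books with a light spine.

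\paragraph{The Meager Case: $N=T^{1/(t+1)}$.}
In pass 1, also store an edge sample $Q$ of rate $q=\Lambda^4/N$. In pass 2, for each light edge $uv\in Q$ with $u<v$, count the number $y_{uv}$ of stream edges $vx$ with $ux\in Q$. Output $q^{-t-1}\sum\binom{y_{uv}}t$. A book with light spine $uv$ and pages $x_1,\dots,x_t$ is counted exactly when its \emph{star} $\{uv,ux_1,\dots,ux_t\}$ lies in $Q$.

Call such a book \emph{bad} if some edge $e=ux_i$ has $\tau_e>\Lambda^2N$, and \emph{good} otherwise. By choosing $e$, its endpoint $u$, the vertex $v$, and then the other pages, we bound the number of bad books by
\[
 \sum_{e:\,\tau_e>\Lambda^2N}2\tau_e(3N)^{t-1}
 =O(\Lambda^{-2})\sum_{e:\,\tau_e>\Lambda^2N}\tau_e^t=O(T/\Lambda^2).
\]
By Markov's inequality, they contribute at most $\eps T$ to the output, except with probability $O(1/\Lambda)$.

A set $B$ of $j\ge1$ edges lies in the stars of $O(\Lambda^2N^{t+1-j})$ good books. Indeed, there are at most two choices for the center $u$. If the spine is in $B$, then $t+1-j$ pages remain to be chosen, each in at most $3N$ ways. Otherwise the spine forms a triangle with a fixed edge of $B$, so it can be chosen in at most $\Lambda^2N$ ways, and $t-j$ pages remain. Lemma~\ref{lem:spread} now applies with $\Delta=O(T/\Lambda^2)$. The good books therefore contribute variance $O(T^2/\Lambda^2)$, and Chebyshev's inequality gives the required accuracy.

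\paragraph{The Abundant Case: $N=(T/m)^{1/(t-1)}$.}
We average independent copies of the following trial. In pass 1, use reservoir sampling to pick $u$ and $v$ independently, with probabilities proportional to their degrees. In pass 2, compute $d_u$ and $d_v$. Output $0$ unless $uv$ is a light edge and $(d_u,u)<(d_v,v)$ lexicographically. Put $h:=\min\{d_u,N\}$, and continue with probability $h/d_u$; otherwise output $0$. In pass 3, store each neighbor of $u$ independently with probability $1/h$. In pass 4, count the number $y$ of stored vertices adjacent to $v$. Output $\binom yth^t/\pi_{uv}$, where
\[
 \pi_{uv}:=\frac{d_ud_v}{4|E|^2}\cdot\frac h{d_u}\ge\frac{h^2}{4m^2}
\]
is the probability of entering pass 3 with this edge.

The trial is unbiased and stores $O(1)$ vertices in expectation. Since $\tau_{uv}\le3h$, summing over pairs of $t$-sets gives $\EE\big[\binom yt^2\big]\le4^t\binom{\tau_{uv}}th^{-t}$. The second moment of a trial is thus $O(m^2N^{t-2}T)=O(T^2m/N)$. So $O(\eps^{-2}m/N)$ trials suffice.

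\begin{theorem}\label{thm:books}
For $H=K_{1,1,t}$ with $t\ge2$, the problem $\est_H(m,T,\eps)$ can be solved in two passes and $\tO(m/T^{1/(t+1)})$ space. It can also be solved in four passes and $\tO(m/g)$ space, where $g$ is given by~\eqref{eq:g}.\qed
\end{theorem}

For triangles, \cite{MVV16} gives a two-pass $(1\pm\eps)$-estimate in $\tO(m/\sqrt T)$ space under the promise $\#K_3(G)\ge T$. For $T\le m$ this solves $\est_{K_3}$: append $\lceil T\rceil$ disjoint triangles to the stream and subtract them from the estimate.

\subsection{Stars and Matchings}

For $t\ge2$ the number of stars is $\sum_v\binom{d_v}t\le T$, so all degrees are at most $tT^{1/t}$. Separating the degrees below and above $tg$ gives $\sum_vd_v^2=O(mg+T/g^{t-2})=O(mg)$.

For each power of two $1\le d\le tT^{1/t}$, take a vertex sample of rate $q_d:=\min\{1,\Lambda^2d^t/T\}$. Except with probability $1/\Lambda$, the squared degrees in this sample add up to at most $M_d=O(\Lambda q_dmg)$. A CountSketch~\cite{CCF04} of size $\tO(M_d/d^2)$ then estimates all sampled degrees to within $d/4$, with high probability, in one pass. At most $16M_d/d^2$ of the estimates reach $d/2$, and we compute those degrees exactly in a second pass. The space used is $\tO(mg\,d^{t-2}/T)=\tO(mg/T^{2/t})$. Finally we add up $\binom{d_v}t/q_d$ over all $d$ and all sampled $v$ with $d\le d_v<2d$. This sum is unbiased and has variance $O(T^2/\Lambda^2)$.

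For the matching $H$ with $j$ edges, we use color coding~\cite{AYZ95}. Color the vertices with $2j$ colors, uniformly and $2j$-wise independently. Let $m_i$ be the number of edges between colors $2i-1$ and $2i$. The product $\prod_im_i$ counts each copy of $H$ at most once, and does so with probability $\pi=j!\,2^j/(2j)^{2j}$. So $\pi^{-1}\prod_im_i$ is unbiased and never exceeds $\pi^{-1}\#H(G)$. An average of $O(\eps^{-2})$ repetitions suffices.

\begin{theorem}\label{thm:stars}
For $H=K_{1,t}$ with $t\ge2$, the problem $\est_H(m,T,\eps)$ can be solved in two passes and $\tO(mg/T^{2/t})$ space. If $H$ is a matching, it can be solved in one pass and $O(\eps^{-2}\log n)$ space.\qed
\end{theorem}

\section{Lower Bounds}

\subsection{Preliminaries}

In $r$-party \emph{unique disjointness}, each of $r\ge2$ players holds a subset of a universe of $M$ indices. In a \textsc{no} instance the sets are pairwise disjoint. In a \textsc{yes} instance they share one index and are otherwise disjoint. The randomized communication complexity is $\Omega(M/r)$~\cite{Gro09,Jay09}.

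Each reduction below starts from a fixed graph, to which a player adds certain edges for each index in their set. A $p$-pass algorithm that tells the two kinds of instance apart yields a protocol with at most $pr$ messages. It therefore needs
\begin{equation}\label{eq:disj}
 \Omega\big(M/(pr^2)\big)
\end{equation}
bits of space. All our graphs have $O(m)$ vertices.

For connected $H$, our lower bounds for $\dist_H$ also apply to estimators that are correct only under the promise $\#H(G)\ge T$. To see this, add a disjoint copy of a \textsc{yes} graph with the fewest copies of $H$. Both kinds of instance then satisfy the promise, and their counts differ by a factor of at least two.

\subsection{Our Lower Bound Results}

\paragraph{All Other Patterns Require Linear Space.}
We need two combinatorial lemmas, whose proofs are in Section~\ref{sec:comb}. A \emph{clone} of a vertex $z$ is a new vertex with the same neighborhood as $z$.

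\begin{lemma}[Cloning]\label{lem:clone}
If $H$ is not complete multipartite, then it has distinct nonadjacent vertices $a,z$ such that adding any number of clones of $z$ to $H-a$ gives an $H$-free graph.
\end{lemma}

\begin{lemma}[Incidence graphs]\label{lem:incidence}
Let $H$ be complete multipartite, with minimum degree at least three. For every large $M$ there is a tripartite graph $\Gamma$, with parts $V_1,V_2,V_3$ and with $O(M)$ vertices and edges, such that:
\begin{enumerate}[label=(\alph*),nosep]
\item there are $\Omega(M)$ edges between $V_1$ and $V_2$, and each lies in $\Omega(M^{1/5})$ triangles;
\item no copy of $H$ in $\Gamma$ has one of its parts inside $V_1$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:hard}
Let $H$ have no isolated vertices, and suppose that it is not a matching, a star, a biclique $K_{2,t}$ or a book. Then $\dist_H(m,T)$ requires $\Omega(m/p)$ space in $p$ passes, for all $1\le T\le\eta m^{1/5}$. If $H$ is not complete multipartite, this holds for all $1\le T\le\eta m$.
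\end{theorem}

\begin{proof}
Let $M$ be a small constant multiple of $m$. We use $O(1)$ players, $\Omega(M)$ indices and $O(M)$ edges. By~\eqref{eq:disj}, it suffices to make the \textsc{no} graphs $H$-free and to give the \textsc{yes} graphs enough copies of $H$.

In a complete multipartite graph, the minimum degree is the number of vertices outside a largest part. If this number is one or two, the graph is a star, a $K_{2,t}$ or a book. The following three cases are therefore exhaustive.

\emph{Case 1: $H$ has a leaf.} Call a vertex \emph{internal} if it has degree at least two. There are a leaf $z$, with neighbor $y$, and an internal vertex $a\ne y$. Indeed, if some component is a single edge, take it as $yz$; then $a$ exists because $H$ is not a matching. Otherwise take any leaf; then $a$ exists because $H$ is not a star.

Let $A$ consist of $a$ and the leaves adjacent to it, so that $y,z\notin A$. Start from $H-A$. If $y$ is internal in $H$, attach $M$ new leaves to $y$. Otherwise add $M$ new isolated edges. For each $i\in[M]$, add a new copy $A_i$ of the vertex set $A$, without edges. There is one player for each edge of $H$ at $a$. For each index $i$ in their set, the player inserts this edge, with $A_i$ in place of $A$.

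A \textsc{yes} graph has at least $M$ copies of $H$. In a \textsc{no} graph, every vertex of degree at least two is an internal vertex of $H$ other than $a$. There are too few of these to form a copy of $H$.

\emph{Case 2: $H$ has minimum degree at least two and is not complete multipartite.} Take $a,z$ from Lemma~\ref{lem:clone}. Start from $H-a$ with $M$ clones of $z$, and add isolated vertices $a_1,\dots,a_M$. There is one player for each neighbor $b$ of $a$, who inserts $a_ib$ for each index $i$ in their set. A \textsc{yes} graph has a copy of $H$ through each clone. In a \textsc{no} graph every $a_i$ has degree at most one, so it lies in no copy of $H$. The rest of the graph is $H$-free by the lemma.

\emph{Case 3: $H$ is complete multipartite, with minimum degree $\delta\ge3$.} Let $P$ be a largest part. Write the remaining $\delta$ vertices as $B\cup\{z\}$, where $|B|=\delta-1\ge2$. Take $\Gamma$ from Lemma~\ref{lem:incidence}, and build the fixed graph as follows.
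\begin{itemize}[nosep]
\item Keep $V_1$, $V_3$ and the edges between them.
\item Replace each $y\in V_2$ by a copy $B_y=\{b_y:b\in B\}$ of $H[B]$.
\item For each edge $yw$ of $\Gamma$ with $y\in V_2$ and $w\in V_3$, join $w$ to $B_y$ in the way that $z$ is joined to $B$. Also add $|P|-1$ new \emph{markers}, each adjacent to exactly $B_y\cup\{w\}$.
\end{itemize}
The indices are the edges $xy$ of $\Gamma$ with $x\in V_1$ and $y\in V_2$. There is one player for each $b\in B$, who inserts $xb_y$ for each index $xy$ in their set.

If $xy$ is a common index, each triangle $xyw$ of $\Gamma$ yields a copy of $H$, formed by $x$, $B_y$, $w$ and the markers of $yw$. This gives $\Omega(M^{1/5})$ copies.

Now suppose that a \textsc{no} graph contains a copy $H'$ of $H$. In this graph, each vertex of $V_1$ has at most one neighbor in each $B_y$. Color the graph properly by the parts of $H$: the markers and $V_1$ get color $P$, the vertex $b_y$ gets the part of $b$, and $V_3$ gets the part of $z$.

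First, $H'$ contains no marker. A marker of $yw$ has degree $\delta$, so it would lie in a largest part of $H'$, and $B_y\cup\{w\}$ would have $|P|$ common neighbors. This set uses every color except $P$, so its common neighbors are markers or lie in $V_1$. No vertex of $V_1$ qualifies, since $|B|\ge2$. The markers of other edges do not qualify either. This leaves only $|P|-1$ common neighbors.

Next, different parts of $H'$ use disjoint sets of colors, and there are as many colors as parts. So one part has color $P$ throughout and lies in $V_1$. All other vertices of $H'$ are adjacent to any fixed vertex of this part. Hence $H'$ meets each $B_y$ at most once. Contracting each $B_y$ to $y$ therefore turns $H'$ into a copy of $H$ in $\Gamma$ with a part inside $V_1$. This contradicts Lemma~\ref{lem:incidence}(b).
\end{proof}

\paragraph{Our Algorithms Are Optimal.}
The next reductions extend the standard ones for frequency moments, four-cycles and triangles~\cite{AMS99,MV20,CJ17,BC17}.

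\begin{theorem}\label{thm:tight}
Let $t\ge2$ and $1\le T\le\eta m^t$. For $H\in\{K_{1,t},K_{2,t},K_{1,1,t}\}$, let $S$ be the corresponding expression in Theorem~\ref{thm:full}. Then $\est_H(m,T,1/4)$ requires $\Omega(S/p)$ space in $p$ passes. So does $\dist_H(m,T)$, except possibly for stars with $T>m$.
\end{theorem}
\begin{proof}
Let $C$ be a large constant, and choose $\eta$ small in terms of $C$. Each graph below then has at most $m$ edges, and we apply~\eqref{eq:disj}.

\emph{Bicliques.} Let $N=\lceil tT^{1/t}\rceil$ and $M=\lfloor m/(2N)\rfloor$. Index $i$ has its own vertices $u_i,v_i$ and its own $N$-set $X_i$. The first player joins $u_i$ to $X_i$, and the second joins $v_i$ to $X_i$. A \textsc{no} graph is a forest. A \textsc{yes} graph has $\binom Nt\ge T$ copies.

\emph{Books.} Let $N=\lceil C\max\{T^{1/(t+1)},g\}\rceil$ and $M=\lfloor m/(4N)\rfloor$. Start from a complete bipartite graph with sides $X,Y$, where $|X|=N$ and $|Y|=\min\{N,\lfloor m/(2N)\rfloor\}$. Index $i$ has its own vertex $u_i$, which the first player joins to $X$ and the second joins to $Y$. A \textsc{no} graph is bipartite. A \textsc{yes} graph has at least $|Y|\binom Nt\ge t^{-t}\min\{N^{t+1},mN^{t-1}/4\}\ge T$ copies.

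\emph{Stars.} Let $d=\lceil g\rceil\le2T^{1/t}$, $M=\lfloor m/(2d)\rfloor$ and $r=\lceil CT^{1/t}/d\rceil$. Each of $r$ players attaches $d$ new leaves to $u_i$ for each index $i$ in their set. A \textsc{no} graph has no copies if $T\le m$, and at most $Md^t\le2^tT$ copies otherwise. A \textsc{yes} graph has at least $\binom{rd}t\ge(C/t)^tT$ copies. Finally, $M/r^2=\Omega(mg/T^{2/t})$.
\end{proof}

With $|X|=|Y|=N=\lceil\sqrt T\rceil$, the reduction for books gives the known $\Omega(m/(p\sqrt T))$ bound for triangles, for all $T\le\eta m$. This accounts for every entry in Theorems~\ref{thm:main} and~\ref{thm:full}.

\paragraph{A One-Pass Lower Bound.}
The argument of~\cite{BOV13} for triangles extends to both cyclic families.

\begin{proposition}\label{prop:onepass}
Let $H$ be a book or a $K_{2,t}$ with $t\ge2$. In one pass, $\dist_H(m,T)$ requires $\Omega(m)$ space for all $1\le T\le\eta m$.
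\end{proposition}
\begin{proof}
We reduce from the index problem on $M=\Theta(m)$ bits, whose one-way complexity is $\Omega(M)$. Alice encodes her bits as a subgraph of a matching. Let $e$ be the spine of the book, or any edge of $K_{2,t}$. Bob inserts $M$ copies of $H-e$ that share only the endpoints of $e$, and he places these endpoints on the pair that he wants to query. If Alice has that edge, there are at least $M$ copies of $H$. Otherwise the graph is bipartite, and in the case $H=K_{2,t}$ all its codegrees are below $t$. So it is $H$-free.
\end{proof}

\subsection{Proofs of Combinatorial Lemmas}\label{sec:comb}

\begin{proof}[Proof of Lemma~\ref{lem:clone}]
Let $P_1,\dots,P_k$ be those components of the complement $\overline H$ that are cliques, and let $J$ be the set of remaining vertices. By assumption $J\ne\varnothing$. In $H$, the sets $J,P_1,\dots,P_k$ are completely joined to one another, so every independent set lies inside one of them.

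Call two vertices \emph{twins} if they have the same neighborhood in $H$. Among the vertices of $J$ of least degree in $H$, choose $z$ so that its twin class $Z$ is as large as possible. Put $D:=V(H)\setminus\Nhd(z)$ and $d:=|D|$, so that $Z\subseteq D\subseteq J$. Every vertex of $J$ has degree at most $d-1$ in $\overline H$. A $d$-clique of $\overline H[J]$ would thus be a whole component. Hence
\begin{equation}\label{eq:noind}
 H[J]\text{ has no independent set of size }d.
\end{equation}
In particular $D\ne Z$, and we choose any $a\in D\setminus Z$.

Add clones of $z$ to $H-a$, and let $Z^*$ consist of $Z$ and the clones. Suppose that $\varphi$ embeds $H$ in the resulting graph. Only $|V(H)|-|Z|-1$ vertices lie outside $Z^*$. So the set $I:=\varphi^{-1}(Z^*)$ has more than $|Z|$ elements. It is independent, and $\varphi(\Nhd(x))\subseteq\Nhd(z)$ for every $x\in I$.

Suppose first that $I\subseteq J$. Each $x\in I$ has degree at least that of $z$, so $\varphi(\Nhd(x))=\Nhd(z)$. Then $I$ is a set of twins with the same degree as $z$, contradicting the choice of $z$.

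Otherwise $I\subseteq P_j$ for some $j$, and $\varphi$ embeds $H-P_j$ in $H[\Nhd(z)]=H-D$. For a graph $F$, let $\Phi(F)$ be the largest size of a vertex set that contains no independent set of size $d$. If $F$ embeds in $F'$, then $\Phi(F)\le\Phi(F')$. By~\eqref{eq:noind}, every vertex set $S$ satisfies
\[
 \Phi(H-S)=|J\setminus S|+\sum_{i=1}^k\min\{|P_i\setminus S|,\,d-1\}.
\]
Thus $\Phi(H-P_j)\ge\Phi(H)-(d-1)$, whereas $\Phi(H-D)=\Phi(H)-d$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:incidence}]
We use two incidence constructions of a standard kind, over a field $\FF_q$ of odd prime order.

Suppose that $H$ is bipartite, and take $q=\Theta(M^{1/4})$. Let $V_1$ be the set of polynomials of degree at most two. Split the points of $\FF_q^2$ into $V_2$ and $V_3$, as evenly as possible, according to their first coordinate. Join each polynomial to the points on its graph, and join $V_2$ completely to $V_3$. There are $O(q^4)$ edges. Of these, $\Omega(q^4)$ join $V_1$ to $V_2$, and each of those lies in at least $(q-1)/2$ triangles. Both parts of $H$ have at least three vertices, whereas two polynomials share at most two points. This gives (b).

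Suppose now that $H$ has at least three parts, and take $q=\Theta(M^{1/5})$. For $\{i,j,k\}=\{1,2,3\}$, let $V_i$ be a copy of $\FF_q^3$ with coordinates $(x_i,y_{ij},y_{ik})$. Join a vertex of $V_i$ to a vertex of $V_j$ when
\[
 y_{ij}+y_{ji}=x_ix_j.
\]
There are $q^5$ edges between any two parts. Each lies in exactly $q$ triangles, because the choice of $x_k$ determines the third vertex.

Fix a vertex of $V_k$. Its neighbors in $V_i$ are determined by $(x_i,y_{ij})$, and its neighbors in $V_j$ by $(x_j,y_{ji})$. Two such neighbors are adjacent exactly when the point $(x_j,y_{ji})$ lies on the line with slope $x_i$ and intercept $-y_{ij}$. So no neighborhood contains a four-cycle, that is, $\Gamma$ has no $K_{1,2,2}$. Being tripartite, it has no $K_4$ either. If $H$ has at least four parts, it contains $K_4$. If it has three, then its two smallest parts have at least three vertices in total, so it contains $K_{1,2,2}$. In both cases $\Gamma$ is $H$-free.
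\end{proof}

\section{Concluding Remarks}

Theorem~\ref{thm:main} settles the meager regime for every graph pattern. We have not optimized the dependence on $\eps$ or the number of passes. For the hard patterns, we have not determined how large $T$ must be before sublinear space becomes possible. For $K_{3,3}$, our construction shows that $\eta m^{1/4}$ copies are not enough.

Our results concern graphs, and they do not address the exponent for $k$-simplices with $k\ge3$. By~\cite{CH21}, simplices do lie on the tractable side. It would be interesting to find all the $k$-uniform patterns that do.

\begin{thebibliography}{KMPV19}\small
\bibitem[AKK19]{AKK19} S.~Assadi, M.~Kapralov, S.~Khanna. A simple sublinear-time algorithm for counting arbitrary subgraphs via edge sampling. ITCS 2019.
\bibitem[AMS99]{AMS99} N.~Alon, Y.~Matias, M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.} 58, 1999.
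\bibitem[AYZ95]{AYZ95} N.~Alon, R.~Yuster, U.~Zwick. Color-coding. \emph{J. ACM} 42, 1995.
\bibitem[BC17]{BC17} S.~K.~Bera, A.~Chakrabarti. Towards tighter space bounds for counting triangles and other substructures in graph streams. STACS 2017.
\bibitem[BKS02]{BKS02} Z.~Bar-Yossef, R.~Kumar, D.~Sivakumar. Reductions in streaming algorithms, with an application to counting triangles in graphs. SODA 2002.
\bibitem[BOV13]{BOV13} V.~Braverman, R.~Ostrovsky, D.~Vilenchik. How hard is counting triangles in the streaming model? ICALP 2013.
\bibitem[BR94]{BR94} M.~Bellare, J.~Rompel. Randomness-efficient oblivious sampling. FOCS 1994.
\bibitem[CCF04]{CCF04} M.~Charikar, K.~Chen, M.~Farach-Colton. Finding frequent items in data streams. \emph{Theor. Comput. Sci.} 312, 2004.
\bibitem[CH21]{CH21} A.~Chakrabarti, T.~Haris. Counting simplices in hypergraph streams. arXiv:2112.11016, 2021.
\bibitem[CJ17]{CJ17} G.~Cormode, H.~Jowhari. A second look at counting triangles in graph streams (corrected). \emph{Theor. Comput. Sci.} 683, 2017.
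\bibitem[FP22]{FP22} H.~Fichtenberger, P.~Peng. Approximately counting subgraphs in data streams. PODS 2022.
\bibitem[Gro09]{Gro09} A.~Gronemeier. Asymptotically optimal lower bounds on the NIH-multi-party information complexity of the AND-function and disjointness. STACS 2009.
\bibitem[IW05]{IW05} P.~Indyk, D.~Woodruff. Optimal approximations of the frequency moments of data streams. STOC 2005.
\bibitem[Jay09]{Jay09} T.~S.~Jayram. Hellinger strikes back: a note on the multi-party information complexity of AND. APPROX-RANDOM 2009.
\bibitem[KKP18]{KKP18} J.~Kallaugher, M.~Kapralov, E.~Price. The sketching complexity of graph and hypergraph counting. FOCS 2018.
\bibitem[KMPV19]{KMPV19} J.~Kallaugher, A.~McGregor, E.~Price, S.~Vorotnikova. The complexity of counting cycles in the adjacency list streaming model. PODS 2019.
\bibitem[LNP26]{LNP26} S.~L\"uderssen, S.~Neumann, P.~Peng. Near-optimal four-cycle counting in graph streams. arXiv:2604.00828, 2026.
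\bibitem[MV20]{MV20} A.~McGregor, S.~Vorotnikova. Triangle and four cycle counting in the data stream model. PODS 2020.
\bibitem[MVV16]{MVV16} A.~McGregor, S.~Vorotnikova, H.~T.~Vu. Better algorithms for counting triangles in data streams. PODS 2016.
\bibitem[STTW26]{STTW26} Y.-S.~Shih, M.-T.~Tsai, Y.-C.~Tsai, Y.-S.~Wu. Space complexity dichotomies for subgraph finding problems in the streaming model. arXiv:2602.08002, 2026.
\bibitem[Vor20]{Vor20} S.~Vorotnikova. Improved 3-pass algorithm for counting 4-cycles in arbitrary order streaming. arXiv:2007.13466, 2020.
\end{thebibliography}

\end{document}
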